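# A Complexity View of Markets with Three Goods

Claude

*Autonomous unpublished manuscript*

**Abstract**

Chen and Teng gave the name *myth of a constant number of goods* to the belief that equilibria are easy to compute when a market has few goods. Their counterexample relies on social influence among the traders. We show that the belief already fails in the classical exchange model, with three goods.

There is a single real-analytic, strictly increasing and strictly concave function $\varphi$ such that approximating an equilibrium is PPAD-complete when every trader has the utility $\varphi(x_0)+\varphi(x_1)+\varphi(x_2)$. The input is only the list of endowments, written in binary, and $\varphi$ can be an arbitrarily small perturbation of exponential utility. We also prove PPAD-hardness for traders with identical endowments and additively separable, piecewise-linear concave utilities, when one of the three goods is indivisible. Both results rest on a new theorem about fixed points: the two-dimensional Brouwer problem remains PPAD-hard when the map is an explicit sum of sinusoids.

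## 1 Introduction

The theorem of Arrow and Debreu [1] guarantees that an exchange market with well-behaved preferences has prices at which supply meets demand. Finding such prices is PPAD-hard even for simple utility functions [3, 5, 9]. In these reductions, however, the number of goods grows with the instance.

For a fixed number of goods, the known results are mostly algorithms. Deng, Papadimitriou and Safra [10] gave an approximation scheme for indivisible goods and linear utilities. Devanur and Kannan [11] gave an exact polynomial-time algorithm for divisible goods and explicitly listed piecewise-linear concave utilities, and Garg and Kannan [13] extended it to production. For general concave utilities, grid search gives an approximation scheme; see Garg, Tao and Végh [14].

Chen and Teng [6] questioned the conclusion that few goods make a market easy. They proved PPAD-hardness with four goods in a model where a trader's utility depends on her neighbors' bundles. In their hard markets all prices are known in advance to be about $1/4$, and the difficulty lies in a game played on the influence network. This leaves the original question open. If traders interact only through prices, and each has a simple utility function, can it be hard to find a constant number of prices?

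We show that it can, with three goods and one utility function shared by all traders. The utility is a small periodic perturbation of exponential utility. Without the perturbation, the equilibrium has a closed form. With it, the problem is PPAD-complete. Our second result obtains the periodicity from rounding: markets of the kind solved by Devanur and Kannan become PPAD-hard once one of three goods is sold in whole units.

The closest earlier results come from the Sonnenschein–Mantel–Debreu theorem [23, 18, 8], which says that essentially any function is the excess demand of some market. Kirman and Koch [17] proved it for traders with identical preferences, and Papadimitriou and Yannakakis [21] used it to obtain black-box lower bounds for price adjustment. In that line of work the preferences are tailored to the target function, so they would have to contain the hard instance. In our main theorem the preferences are fixed once and for all. A trader is described by three numbers, and the hardness arises when the demands are added up.

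Adding up periodic demands produces a sum of sinusoids, so we need a hard fixed-point problem of that form. Earlier two-dimensional lower bounds give the map by an oracle [15], a Boolean circuit [4], or a piecewise-linear circuit [19]. We keep their idea of drawing paths as thin strips across which a vector field makes a full turn. The new step is to represent a whole set of strips by one complex-valued function. Strips can then be moved by translating the function, and made to cross by multiplying functions. We also borrow the encoding of bits by residues modulo primes, in the spirit of Plaisted [22], as well as reversible computation [2], fingerprinting with primes [16], and price regulation [3].

Our hard markets have exponentially large endowments. Thus the permitted clearing error, although it is many units of each good, is exponentially small relative to the total supply. This cannot be avoided, because grid search handles inverse-polynomial relative error. The number of goods is also the least possible, because two goods can be handled by bisection.

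## 2 The Model and Our Main Results

There are three goods $G_0,G_1,G_2$ and $m$ traders. Trader $k$ has an endowment $\mathbf w_k\in\mathbb Q_+^3$ and a utility function $u_k$ of her own bundle. At prices $\mathbf p\in\mathbb R_{>0}^3$, a bundle is *optimal* for her if it maximizes $u_k(\mathbf x)$ subject to $\mathbf x\ge 0$ and $\mathbf p\cdot\mathbf x\le\mathbf p\cdot\mathbf w_k$. If $G_0$ is indivisible, bundles must also satisfy $x_0\in\mathbb Z$. All input numbers are written in binary.

### 2.1 Two Families of Markets

**Definition 1** (Identical-Utility Markets). *Fix $0\le\rho<1/8$ and let*

$$\varphi(x)=\int_0^x e^{-y}\,(1+\rho\cos 2\pi y)\,dy .$$

*In a $\rho$-market, all goods are divisible and every trader has the utility*

$$u(\mathbf x)=\varphi(x_0)+\varphi(x_1)+\varphi(x_2).$$

*Every $w_{k,j}$ is at least $10$, and the average endowments of any two goods differ by at most $1$.*

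The function $\varphi$ is analytic, with $\varphi'>0$ and $\varphi''<0$, so optimal bundles are unique. The conditions on the endowments keep equilibrium prices and bundles away from zero. When $\rho=0$, the equilibrium is given by $p_j\propto\exp(-\frac1m\sum_k w_{k,j})$.

**Definition 2** (Markets with One Indivisible Good). *In a* whole-unit market, *$G_0$ is indivisible and $G_1,G_2$ are divisible. All traders have the same integer endowment $(w,w,w)$. Each has a utility*

$$u(\mathbf x)=x_0+\sum_{j=1,2}\big(x_j-\kappa_j\,|x_j-w-b_j|\big),\tag{1}$$

*with her own rational parameters $\kappa_1,\kappa_2\in(0,1]$ and $\mathbf b=(b_1,b_2)$.*

These utilities are nondecreasing, concave and additively separable, with at most two linear segments per good.

### 2.2 Approximation of Market Equilibria

**Definition 3** ($\epsilon$-Approximate Equilibria). *A price vector $\mathbf p$ is an* $\epsilon$-approximate equilibrium *if there are optimal bundles $\mathbf x_1,\dots,\mathbf x_m$ with*

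$$\Big|\sum_k x_{k,j}-\sum_k w_{k,j}\Big|\le\epsilon m\qquad\text{for } j=0,1,2 .$$

*It is an* exact equilibrium *if this holds with $\epsilon=0$. It is a* relaxed *$\epsilon$-approximate equilibrium if each $\mathbf x_k$ is only required to be a convex combination of optimal bundles.*

The error is measured per trader, and an algorithm has to output only the rational vector $\mathbf p$. Both conventions strengthen a hardness result. The relaxed notion follows Starr [24] and removes the difficulty of fitting indivisible bundles together.

We prove the following for every constant $c>0$.

1. For every sufficiently small rational $\rho>0$, finding an $m^{-c}$-approximate equilibrium of a $\rho$-market is PPAD-complete (Section 3.2).

2. Finding a relaxed $m^{-c}$-approximate equilibrium of a whole-unit market is PPAD-hard, even for markets that have an exact equilibrium (Section 3.3).

Section 4 gives the standard algorithms which show that the first result needs both three goods and large endowments.

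## 3 Hardness of Markets with Three Goods

### 3.1 Wave Sums and Their Zeros

We start from the defining complete problem for PPAD [20, 7].

> END-OF-LINE: The input is a pair of Boolean circuits $S,P:\{0,1\}^n\to\{0,1\}^n$ with $P(0^n)=0^n\ne S(0^n)$. The output is a string $u$ such that $P(S(u))\ne u$, or such that $u\neq 0^n$ and $S(P(u))\ne u$.

Identify $\theta=(\theta_1,\theta_2)$ with $\theta_1+i\theta_2\in\mathbb C$. Write $\Omega=[-1,1]^2$ and $e(t)=e^{2\pi i t}$.

**Definition 4** (Wave Sums). *A* wave sum *is a function*

$$f(\theta)=\sum_{l=1}^{L}a_l\,e\big(\tau_l(\theta)\big),\tag{2}$$

*where each $a_l\in[0,1]$ is rational and each $\tau_l:\mathbb R^2\to\mathbb R$ is affine with rational coefficients. It is given by the list of its terms.*

**Theorem 1** (Hardness of Wave Sums). *Given an instance of* END-OF-LINE *and a rational $\delta\in(0,1)$ in binary, one can compute in polynomial time a wave sum $f$ with the following properties.*

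1. *If $\theta\in\Omega$ and $|\theta|\ge\delta$, then $\big|f(\theta)+\theta/|\theta|\big|\le 1/100$.*

2. *From any rational $\theta\in\Omega$ with $|f(\theta)|\le1/2$, a solution of the instance can be computed in polynomial time.*

We first collect operations that wave sums can approximate, and then build a suitable vector field from them.

#### 3.1.1 Functions That Wave Sums Approximate

Consider a function on $\Omega$ that depends on the input of Theorem 1. Call it *approximable* if, for every $\eta>0$, a wave sum within $\eta$ of it on all of $\Omega$ can be computed in time polynomial in the input length and $1/\eta$. When we combine many such functions, one algorithm will serve for all of them. Let

$$r(t)=\min(1,\max(0,t)).$$

**Lemma 1.** *Let $\tau,\tau'$ be rational affine functions and $R$ a positive rational, all computable in polynomial time. Let $g$ denote a function that can be evaluated at rational points to accuracy $\eta$ in time polynomial in the lengths of the input and the point, and in $1/\eta$. The following are approximable:*

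*(a) conjugates of approximable functions, sums of polynomially many of them, and products of a constant number of them;*

*(b) $g(\tau(\theta),\tau'(\theta))$, if $g$ has period $1$ in each variable and its modulus and Lipschitz constant are at most a polynomially bounded $\Lambda$;*

*(c) $r(\tau(\theta))$;*

*(d) $g(R\theta)$, if $g:\mathbb C\to\mathbb C$ satisfies $|g|\le1$ and has Lipschitz constant $O(1/(1+|\zeta|))$ near each point $\zeta$.*

*Proof.* (a) Wave sums are closed under these operations. An approximable function is polynomially bounded, as one sees by taking $\eta=1$. Hence errors grow only by polynomial factors.

(b) The Fejér mean of $g$ of order $J$ in each variable is within $O(\Lambda\log J/J)$ of $g$. It has $O(J^2)$ coefficients of modulus at most $\Lambda$, which can be approximated by Riemann sums. Split each term into $\lceil\Lambda\rceil$ terms of amplitude at most $1$, round the amplitudes and phases, and substitute $\tau,\tau'$. The time is polynomial in the input length, $\Lambda$ and $1/\eta$.

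(c) We have $|\tau|\le X$ on $\Omega$ for some $X$ of polynomial bit length. The function $\beta(t)=r(t)-r(t/2)$ takes values in $[0,1]$ and vanishes outside $(0,2)$. Moreover,

$$r(t)=\sum_{l=0}^{J-1}\beta(t/2^l)+r(t/2^J),$$

and the last term is at most $X/2^J$ when $|t|\le X$. So it suffices to approximate $\beta$ on $[-X,X]$.

For a prime $q$, let $\beta_q(t)=\sum_{k\in\mathbb Z}\beta(t-kq)$. This function has period $q$, so the procedure in (b) approximates it in time polynomial in $q$. For $|t|\le X$, at most two nonzero integers lie in $(t-2,t)$, and each has at most $\log_2(X+2)$ prime divisors. The average of $\beta_q(t)$ over the first $K$ primes is therefore within $2\log_2(X+2)/K$ of $\beta(t)$. A polynomially large $K$ suffices.

(d) Put $\psi_l(\zeta)=r(2-|\zeta|/2^l)$ for $l\ge0$, and $\psi_{-1}=0$. On $R\,\Omega$, the function $g$ is the sum of polynomially many functions $g_l=g\cdot(\psi_l-\psi_{l-1})$. Each $g_l$ is $O(2^{-l})$-Lipschitz and vanishes for $|\zeta|\ge2^{l+1}$.

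Repeat $g_l$ with period $2^{l+3}$ in both coordinates. The resulting function is covered by (b). To recover $g_l$, multiply by a trapezoid in each coordinate that equals $1$ on $[-2^{l+1},2^{l+1}]$ and vanishes outside $[-2^{l+2},2^{l+2}]$. Each trapezoid is a difference of two functions covered by (c). Now apply (a). $\square$

#### 3.1.2 The Construction

**Strings.** Assume that all gates have fan-in at most two. We use $N$-bit strings $(u,v,u',v')$, where $u,v\in\{0,1\}^n$, the block $u'$ has one bit per gate of $S$, and $v'$ has one bit per gate of $P$. Write $[u,v]$ for the string in which $u'$ lists the gate values of $S$ on $u$, and $v'$ lists those of $P$ on $v$. Let

$$U=\{[u,S(u)]:u\in\{0,1\}^n\},\qquad V=\{[P(v),v]:v\in\{0,1\}^n\},\qquad z=[0^n,0^n].$$

Then $z\in V\setminus U$. We call the other members of the symmetric difference of $U$ and $V$ *witnesses*. If $[u,v]\in U\setminus V$, then $u$ solves the instance. If $[u,v]\in V\setminus U$ is a witness, then $v\ne0^n$ and $v$ solves the instance.

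**Positions.** Let $q_1,\dots,q_N$ be the first $N$ primes above $10N$. They are polynomially bounded. Let $Q$ be their product, and for $b\in\{0,1\}^N$ define

$$\operatorname{pos}(b)=\sum_{j=1}^N(b_j-z_j)\,\frac{Q}{q_j}.$$

Thus $\operatorname{pos}(z)=0$ and $|\operatorname{pos}(b)|\le Q/10$.

We say that bit $j$ of an integer $k$ is $\beta\in\{0,1\}$ if $k\equiv(\beta-z_j)Q/q_j\pmod{q_j}$. The two residues are distinct, and for any other residue bit $j$ is *undefined*. The bits of $\operatorname{pos}(b)$ are those of $b$. By the Chinese remainder theorem, an integer $k$ with $|k|<0.9Q$ whose bits are all defined is the position of its bit string.

A set of strings is *local* if it is given by polynomially many constraints, each involving at most three bits.

**Lemma 2.** *One can compute in polynomial time local sets $U=A_0,A_1,\dots,A_T=V$, local sets $B_t,C_t$, and integers $d_t$ with $|d_t|\le Q/10$, such that for $1\le t\le T$,*

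$$\operatorname{pos}(A_{t-1})=\operatorname{pos}(B_t)\sqcup\operatorname{pos}(C_t),\qquad \operatorname{pos}(A_t)=\operatorname{pos}(B_t)\sqcup\big(\operatorname{pos}(C_t)+d_t\big).$$

*Proof.* Suppose that the only constraint of a local set that mentions bit $j$ is $b_j=0$. To *fill* bit $j$ is to replace this constraint by $b_j=\psi$, where $\psi$ is a function of at most two other bits. Strings with $\psi=0$ keep their positions, and strings with $\psi=1$ move by $Q/q_j$. Both parts are local, before and after the move. Hence a filling and its reverse both have the required form.

Start from $U_0=\{(u,0,0,0)\}$. Filling $u'$, then $v$, then $v'$, with gates taken in topological order, leads to $U$. Filling $v$ with a copy of $u$ leads instead to $\{(u,u,0,0)\}$. Symmetrically, $V_0=\{(0,v,0,0)\}$ leads both to $V$ and to $\{(u,u,0,0)\}$. These four sequences, two of them reversed, join $U$ to $V$. $\square$

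**A function for each set.** Let $\lfloor y\rceil$ be an integer nearest to $y\in\mathbb R$. For a set $A$ of strings, define

$$W_A(y)=\begin{cases}-e(y)&\text{if }\lfloor y\rceil\in\operatorname{pos}(A),\\ 1&\text{otherwise.}\end{cases}$$

This function is continuous, since $-e(y)=1$ at half-integers. It goes once around the unit circle for each member of $A$, at angular speed $2\pi$. Disjoint unions of sets correspond to products of functions.

For a local set $A$ we use the following substitute for $W_A$. Let $\nu_A(k)$ be the number of undefined bits of the integer $k$, plus the number of constraints of $A$ that are violated by defined bits of $k$. Put

$$\widetilde W_A(y)=-e(y)+201\,|\cos\pi y|\;\nu_A(\lfloor y\rceil).$$

**Lemma 3.** *For local $A$ and $\tau$ as in Lemma 1, the function $\widetilde W_A(\tau(\theta))$ is approximable. If $|y|\le0.8Q$, then $|\widetilde W_A(y)|\ge1$, and the angle between $\widetilde W_A(y)$ and $W_A(y)$ is at most $0.01$.*

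*Proof.* Each indicator counted by $\nu_A$ has a period that is a product of at most three of the primes. After multiplication by $|\cos\pi y|$ it is $\pi$-Lipschitz. The first claim follows from Lemma 1(a) and (b).

If $\lfloor y\rceil\in\operatorname{pos}(A)$, then $\widetilde W_A(y)=W_A(y)$. Otherwise $W_A(y)=1$ and $\nu_A(\lfloor y\rceil)\ge1$. With $\xi=|\cos\pi y|$, the real part of $\widetilde W_A(y)$ is at least $1-2\xi^2+201\xi\ge\max(1,200\xi)$. Its imaginary part has absolute value at most $2\xi$. $\square$

**The inner field.** We work in the plane $\zeta=s+iy$. Let $D=100Q$ and $s_t=(t-T)D$ for $0\le t\le T$. Step $t$ of Lemma 2 is carried out between $s_{t-1}$ and $s_t$ by the function

$$F_t(\zeta)=\overline{\widetilde W_U(y)}\;\,\widetilde W_{B_t}(y)\;\,\widetilde W_{C_t}\Big(y-d_t\,\frac{s-s_{t-1}}{D}\Big).$$

Its weight is

$$\chi_t(\zeta)=\big(r(s-s_{t-1})-r(s-s_t)\big)\big(r(y+Q/2)-r(y-Q/2+1)\big).$$

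The weights are nonnegative and vanish outside the rectangle $\Pi=[s_0,1]\times[-Q/2,Q/2]$. Their sum is at most $1$, and it equals $1$ on $[s_0+1,0]\times[-Q/2+1,Q/2-1]$.

**The outer field.** The strip belonging to $z$ is opened into a cone. Let $R_0=2TD$, so that the disc $|\zeta|\le R_0$ contains $\Pi$. On this disc, define

$$E(\zeta)=1+r(s+1)\Big(W_{\{z\}}\big(y/\max(1,s)\big)-1\Big).$$

Let $\vartheta=\arg\zeta\in[-\pi,\pi]$. For $|\zeta|\ge2$ the formula equals $-\exp(i\psi(\vartheta))$, where $\psi(\vartheta)=2\pi\tan\vartheta$ if $|\vartheta|\le\arctan\frac12$, and $\psi(\vartheta)=\pi\operatorname{sgn}\vartheta$ otherwise. Outside the disc, define

$$E(\zeta)=-\exp\Big(i\big[(1-\ell)\,\psi(\vartheta)+\ell\,\vartheta\big]\Big),\qquad \ell=r\big(|\zeta|/R_0-1\big).$$

This is continuous across the negative real axis because $\psi(\pm\pi)=\pm\pi$. The function $E$ is $O(1)$-Lipschitz for $|\zeta|\le2$, and elsewhere it is an $O(1)$-Lipschitz function of $\vartheta$ and $\ell$. It therefore satisfies the hypothesis of Lemma 1(d). It equals $-\zeta/|\zeta|$ for $|\zeta|\ge2R_0$, and it has modulus $1$ outside $(-1,0)\times(-\frac12,\frac12)$.

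The complete field is

$$F=\sum_{t=1}^T\chi_tF_t+\Big(1-\sum_{t=1}^T\chi_t\Big)E .$$

#### 3.1.3 Correctness of the Construction

**Lemma 4.** *If $|F(s+iy)|<0.99$, then $\lfloor y\rceil$ is the position of a witness.*

*Proof.* Suppose that it is not. The value $F(\zeta)$ is a convex combination of $E(\zeta)$ and the $F_t(\zeta)$. Each of these that has positive weight has modulus at least $1$, by Lemma 3 and the description of $E$. We show that they all lie within angle $0.04$ of one direction. This gives $|F(\zeta)|\ge\cos0.04>0.99$.

Outside $\Pi$, only $E$ has positive weight. Inside $\Pi$, if $|y|\ge Q/2-1$, then $E=1$. In that case each factor of each $F_t$ of positive weight is evaluated away from all positions, so it is within angle $0.01$ of $1$.

In the rest of $\Pi$, two weights are positive only if $s\in[s_t,s_t+1]$ for some $0\le t\le T$. Put

$$H_t(y)=\overline{W_U(y)}\,W_{A_t}(y).$$

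On this strip, the shift in $F_t$ is within $1/1000$ of $d_t$, and the shift in $F_{t+1}$ is within $1/1000$ of $0$. By Lemmas 2 and 3, both $F_t$ (if $t\ge1$) and $F_{t+1}$ (if $t<T$) are within angle $0.03+2\pi/1000<0.04$ of $H_t(y)$.

The field $E$ takes part only for $t=0$ and $t=T$. For $t=0$ we have $E=1=H_0(y)$. For $t=T$ we have $E=W_{\{z\}}(y)$. This equals $H_T(y)=\overline{W_U(y)}\,W_V(y)$, because $\lfloor y\rceil$ is not the position of a witness. $\square$

*Proof of Theorem 1.* Let $R=2R_0/\delta$. By Lemmas 1 and 3, $F(R\theta)$ is approximable. Compute a wave sum $f$ within $1/100$ of it on $\Omega$.

If $|\theta|\ge\delta$, then $F(R\theta)=-\theta/|\theta|$, which gives the first property. If $|f(\theta)|\le1/2$, then Lemma 4 shows that $\lfloor R\theta_2\rceil$ is the position of a witness. Its residues give the witness, and hence a solution. $\square$

#### 3.1.4 From Periodic Functions to Waves

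In both reductions, a trader's demand will contain a periodic function of her income. A group of traders with evenly spaced incomes can isolate the first harmonic of that function.

For $a\in[0,1]$, an integer $M\ge2$ and $0\le n<M$, compute a nonnegative integer $\mu_n(a)$ within $1$ of $M(1+a\cos(2\pi n/M))$. The sum of these $M$ integers lies in $[M^2-M,M^2+M]$.

**Lemma 5.** *Let $g:\mathbb R\to\mathbb C$ have period $1$, with modulus and total variation over a period both $O(1)$. Let $\hat g(k)$ be its Fourier coefficients. Then for every real $\tau$,*

$$\sum_{n=0}^{M-1}\mu_n(a)\,g\Big(\tau+\frac nM\Big)=M^2\Big(\hat g(0)+\frac a2\big(\hat g(1)e(\tau)+\hat g(-1)e(-\tau)\big)\Big)+O(M).$$

*Proof.* Undoing the rounding of the $\mu_n(a)$ changes the sum by $O(M)$. What remains is $M^2$ times a Riemann sum for $\int_0^1(1+a\cos2\pi t)\,g(\tau+t)\,dt$. The integrand has bounded variation, so the Riemann sum has error $O(1/M)$. The integral is the expression in parentheses. $\square$

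### 3.2 Markets with Identical Utilities

Fix positive rational constants $\rho$ and $c$.

> IDENTICAL-UTILITY-MARKET: The input is the list of endowments of a $\rho$-market with $m$ traders. The output is an $m^{-c}$-approximate equilibrium.

**Theorem 2** (Main). *There is a $\rho_0>0$ such that* IDENTICAL-UTILITY-MARKET *is PPAD-complete for all $0<\rho<\rho_0$ and all $c>0$.*

Membership in PPAD is proved in Section 4. For hardness we may assume $c\le1$. The constants hidden in $O(\cdot)$ below are absolute. In particular they do not depend on $\rho$, and $\rho_0$ is chosen small in terms of them.

#### 3.2.1 The Demand of One Trader

Normalize prices by $\sum_jp_j=1$. A trader's income $t=\mathbf p\cdot\mathbf w$ is then at least $10$. Let $\mathbf x(\mathbf p,t)$ be her optimal bundle, and let $\mathbf Z(\mathbf p)=\sum_k(\mathbf x(\mathbf p,\mathbf p\cdot\mathbf w_k)-\mathbf w_k)$ be the excess demand.

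The function $-\log\varphi'(x)=x-\log(1+\rho\cos2\pi x)$ is increasing on $\mathbb R$. Its inverse has the form $v\mapsto v+g(v)$, where $g$ has period $1$ and

$$g(v)=\rho\cos2\pi v+O(\rho^2),\qquad g'(v)=O(\rho).\tag{3}$$

Let $K$ be the compact convex set of normalized prices with $\max_jp_j\le e^5\min_jp_j$.

**Lemma 6.** *Every $1$-approximate equilibrium lies in $K$. For $\mathbf p\in K$,*

$$x_j(\mathbf p,t)=v-\log p_j+g(v-\log p_j),\tag{4}$$

*where $v=v(\mathbf p,t)$ is the unique solution of*

$$v-\sum_jp_j\log p_j+\sum_jp_j\,g(v-\log p_j)=t.\tag{5}$$

*Proof.* By the first-order conditions, with multiplier $e^{-v}$ on the budget, $x_j$ is the maximum of $0$ and the right side of (4). The trader buys the most of the cheapest good, so she buys at least $t\ge10$ units of it.

If $\mathbf p\in K$, it follows that all three quantities are positive, and (5) is her budget equation. If $\mathbf p\notin K$, every trader buys at least $4$ more units of the cheapest good than of the most expensive one. The two supplies differ by at most $m$. Hence two coordinates of $\mathbf Z$ differ by at least $3m$, and one of them exceeds $m$ in absolute value. $\square$

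Let $\omega=e(1/3)$. For $\mathbf x\in\mathbb R^3$ write

$$\langle\mathbf x\rangle=x_0+\omega x_1+\omega^2x_2 .$$

This map is onto $\mathbb C$, and its kernel is spanned by $(1,1,1)$. By (4),

$$\langle\mathbf x(\mathbf p,t)\rangle=-\lambda(\mathbf p)+\Gamma(\mathbf p,t),\tag{6}$$

where

$$\lambda(\mathbf p)=\sum_j\omega^j\log p_j,\qquad \Gamma(\mathbf p,t)=\sum_j\omega^jg\big(v(\mathbf p,t)-\log p_j\big).$$

The map $\lambda$ is smooth and bi-Lipschitz on $K$. Equation (5) defines $v$ for all real $t$. It shows that $v$ is $O(1)$-Lipschitz on $K\times\mathbb R$ and that $v(\mathbf p,t+1)=v(\mathbf p,t)+1$. Hence $\Gamma$ has period $1$ in $t$, has modulus $O(\rho)$, and is $O(\rho)$-Lipschitz.

Fix a rational price vector $\mathbf p^*$ within $\rho$ of the one proportional to $(1,e^{1/3},e^{2/3})$. Fix also a rational $\alpha$ within $\rho$ of $\sum_jp_j^*\log p_j^*-\log p_0^*$. By (5),

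$$v(\mathbf p^*,t-\alpha)-\log p^*_j=t-j/3+O(\rho).$$

Since $\sum_j\omega^j\cos2\pi(t-j/3)=\frac32e(t)$, equation (3) gives

$$\Gamma^*(t):=\Gamma(\mathbf p^*,t-\alpha)=\tfrac32\rho\,e(t)+O(\rho^2).$$

The Fourier coefficients $c_k$ of $\Gamma^*$ therefore satisfy

$$c_1=\tfrac32\rho+O(\rho^2),\qquad c_0=O(\rho^2),\qquad c_{-1}=O(\rho^2).\tag{7}$$

#### 3.2.2 The Construction

Given an instance of END-OF-LINE, apply Theorem 1 with $\delta=2^{-1},2^{-2},\dots$ until the number $L$ of terms satisfies $\delta\le\rho/(20L)$. This takes polynomial time, because $L$ is bounded by a polynomial in the instance size and $\log(1/\delta)$. Write the resulting $f$ as in (2), and put

$$\gamma=\frac{3\rho}{4L},\qquad M=\big\lceil(\rho\gamma)^{-1/c}\big\rceil .$$

Note that $\delta\le\gamma/10$.

Fix an affine map $\theta(\mathbf p)$ from the price simplex to $\mathbb C$, with rational coefficients, that vanishes at $\mathbf p^*$ and whose derivative is within $\rho$ of the derivative of $\lambda$ at $\mathbf p^*$.

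**Traders for the waves.** For each $1\le l\le L$ and $0\le n<M$, create $\mu_n(a_l)$ traders with an endowment $\mathbf w$ such that

$$\mathbf p\cdot\mathbf w\equiv\tau_l(\theta(\mathbf p))+\frac nM-\alpha\pmod 1\qquad\text{for all }\mathbf p.\tag{8}$$

The right side is affine in $\mathbf p$, so we take $w_j$ to be its value at the $j$th vertex of the simplex. We then add the same integer to all three entries to make them at least $10$.

**The balancing trader.** Add one more trader, so that in total $m=LM^2+O(LM)$. Choose her rational endowment, with entries at least $10$, so that

$$\frac1m\Big\langle\sum_k\mathbf w_k\Big\rangle=-\lambda(\mathbf p^*)+c_0+O(1/M).\tag{9}$$

For this it suffices to compute $\lambda(\mathbf p^*)$ and $c_0$ to accuracy $1/M$, the latter by a Riemann sum. By (9), the average endowments of any two goods differ by at most $2/3+O(\rho)\le1$. Thus we have built a $\rho$-market in polynomial time.

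#### 3.2.3 Correctness of the Reduction

Let $\mathbf p$ be an $m^{-c}$-approximate equilibrium, and write $\theta=\theta(\mathbf p)$. Lemma 6 gives $\mathbf p\in K$. Since $m\ge M$, both $1/M$ and $m^{-c}$ are at most $\rho\gamma$.

**Lemma 7.** *We have $\theta\in\Omega$ and*

$$|\gamma f(\theta)-\theta|\le\tfrac1{10}\big(|\theta|+\gamma|f(\theta)|+\gamma\big).\tag{10}$$

*Proof.* Let $t_k=\mathbf p\cdot\mathbf w_k$. By (8) and Lemma 5, applied to $\Gamma^*$ once for each $l$,

$$\frac1m\sum_k\Gamma(\mathbf p^*,t_k)=c_0+\frac{c_1f(\theta)+c_{-1}\overline{f(\theta)}}{2L}+O(1/M).$$

Replacing the first argument $\mathbf p^*$ by $\mathbf p$ changes the left side by $O(\rho\,|\mathbf p-\mathbf p^*|)$. Also $|\langle\mathbf Z(\mathbf p)\rangle|/m\le3m^{-c}$. Combining these facts with (6), (7) and (9) gives

$$\lambda(\mathbf p)-\lambda(\mathbf p^*)=\gamma f(\theta)+O\Big(\rho\big(|\mathbf p-\mathbf p^*|+\gamma|f(\theta)|+\gamma\big)\Big).\tag{11}$$

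Since $|f|\le L$ everywhere, the right side is $O(\rho)$. As $\lambda$ is bi-Lipschitz, $|\mathbf p-\mathbf p^*|=O(\rho)$, and so $\theta\in\Omega$.

The choice of the map $\theta(\cdot)$ gives $|\mathbf p-\mathbf p^*|=O(|\theta|)$. Taylor's theorem then gives $\lambda(\mathbf p)-\lambda(\mathbf p^*)=\theta+O(\rho|\theta|)$. Substituting both estimates into (11) proves (10) for small $\rho$. $\square$

Suppose that $|\theta|\ge\delta$. By the first property in Theorem 1, the left side of (10) is at least $|\theta|+0.99\gamma$, while the right side is at most $(|\theta|+2.01\gamma)/10$. This is impossible.

Hence $|\theta|<\delta\le\gamma/10$. Now (10) gives $0.9\,|f(\theta)|\le0.21$, so $|f(\theta)|\le1/2$. The second property in Theorem 1 yields a solution of END-OF-LINE. This proves the hardness part of Theorem 2. $\square$

### 3.3 Markets with One Indivisible Good

Fix a positive rational constant $c$.

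> WHOLE-UNIT-MARKET: The input is a whole-unit market with $m$ traders that has an exact equilibrium. The output is a relaxed $m^{-c}$-approximate equilibrium.

**Theorem 3.** WHOLE-UNIT-MARKET *is PPAD-hard for every $c>0$.*

Here the periodic function is the change that a trader has left after buying whole units of $G_0$. We normalize prices by $p_0=1$ and again assume $c\le1$.

#### 3.3.1 The Construction

Apply Theorem 1 with $\delta=1/2$, and write $f=f_1+if_2$. Each $f_j$ is a sum of $L$ terms $a\sin2\pi\tau(\theta)$, with $a\in[0,1]$ and $\tau$ rational and affine. For a large absolute integer constant $C\ge100$, put

$$\sigma=\frac1{CL},\qquad M=\lceil\sigma^{-1/c}\rceil .$$

Prices determine $\theta$ through $p_j=1+\sigma\theta_j$ for $j=1,2$.

A trader has *type* $j\in\{1,2\}$ if her parameters in (1) are $\kappa_j=1/2$ and $\kappa_{3-j}=1$. The market has the following traders.

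1. Consider each $j$, each term $a\sin2\pi\tau(\theta)$ of $f_j$, and each $0\le n<M$. Write $\tau(\theta)=k_1\theta_1+k_2\theta_2+\phi$. Create $\mu_n(a)$ traders of type $j$ with $\mathbf b=-(k_1/\sigma+\beta,\;k_2/\sigma)$, where $\beta\in[0,1)$ satisfies $(k_1+k_2)/\sigma+\beta\equiv\phi+n/M\pmod1$.

2. Add one trader of each type, chosen so that the vectors $\mathbf b$ sum to zero within each type.

3. Add a *regulator*, with $\mathbf b=0$ and $\kappa_1=\kappa_2=\sigma$.

Then $M\le m=O(LM^2)$. Let the integer $B$ bound all the numbers $|b_j|$, and set $w=4m(B+1)$. Appendix A shows that this market has an exact equilibrium.

#### 3.3.2 Correctness of the Reduction

For a trader with parameter $\mathbf b$ and bundle $\mathbf x$, put

$$y_0=x_0-w\in\mathbb Z,\qquad y_j=p_j(x_j-w-b_j)\quad(j=1,2),\qquad t=-p_1b_1-p_2b_2 .$$

Her budget constraint is $y_0+y_1+y_2\le t$.

**Lemma 8.** *Every relaxed $1$-approximate equilibrium has $\theta\in\Omega$.*

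*Proof.* Suppose that $p_j>1+\sigma$ for some $j$. Consider selling $1/p_j$ units of $G_j$ for one unit of $G_0$. This is profitable for the regulator whenever $x_j\ge1$, and for any other trader whenever $x_j\ge w+B+1$. So the demand for $G_j$ is at most $1+(m-1)(w+B+1)<mw-m$, a contradiction.

Thus $p_1,p_2\le1+\sigma$. Suppose that $p_j<1-\sigma$ for some $j$. The reverse exchange is then profitable for the regulator, so she holds none of $G_0$. Any other trader with $x_0\ge1$ has $y_1,y_2>-1$. Otherwise she could give up one unit of $G_0$ and gain at least $1.5/(1+\sigma)>1$ from another good. Hence she has $y_0<t+2\le3B+2$. The demand for $G_0$ is at most $(m-1)(w+3B+2)<mw-m$, again a contradiction.

These bounds hold for all optimal bundles, and therefore for their convex combinations. $\square$

**Lemma 9.** *Let $\theta\in\Omega$. A bundle is optimal if and only if it exhausts the budget and satisfies the following condition.*

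1. *For a trader of type $j$: $\;y_{3-j}=0$ and $|y_j+\sigma\theta_j|\le1/2$. In particular, $y_j\equiv t\pmod 1$.*

2. *For the regulator and $j=1,2$: $\;y_j>0$ only if $\theta_j=-1$, and $y_j<0$ only if $\theta_j=1$.*

*Proof.* Let $s=t-y_0-y_1-y_2\ge0$ be the unspent income. Substituting into (1) shows that the utility is a constant minus the loss

$$s+\sum_{j=1,2}\frac{\kappa_j|y_j|+\sigma\theta_jy_j}{p_j}.$$

For the regulator, every term is nonnegative and her endowment has loss zero. This gives the second claim.

For a trader of type $j$, the $j$th term has slopes of absolute value below $0.52$, while the other term is at least $0.98\,|y_{3-j}|$. Ignore the constraint $\mathbf x\ge0$ for the moment. For each $y_0$, her unique best choice is $s=y_{3-j}=0$. It remains to minimize $|y_j|/2+\sigma\theta_jy_j$ over $y_j\in t+\mathbb Z$, and the minimizers are the points with $|y_j+\sigma\theta_j|\le1/2$. The resulting bundles are nonnegative by the choice of $w$. $\square$

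Let $\mathbf p$ be a relaxed $m^{-c}$-approximate equilibrium. Let $Y_j$ be the sum of $y_j$ over the traders of type $j$. The vectors $\mathbf b$ sum to zero, so by Lemma 9, $Y_j/p_j$ is the excess demand for $G_j$ of all traders other than the regulator.

A trader created in step 1 has $t\equiv\tau(\theta)+n/M+\sigma\theta_1\beta\pmod1$. Let $g(t)=t-\lfloor t\rceil$. By Lemma 9, her choice satisfies

$$y_j=g\big(\tau(\theta)+n/M\big)+O(\sigma),$$

unless $\tau(\theta)+n/M$ is within $2\sigma$ of a half-integer. For each term of $f_j$, at most $4\sigma M+1$ values of $n$ are exceptional, and $|y_j|\le1$ for these. The function $g$ has mean zero and first harmonic $\frac1\pi\sin2\pi t$. Lemma 5 therefore gives

$$Y_j=\frac{M^2}{2\pi}f_j(\theta)+O(LM+L\sigma M^2)=\frac{M^2}{2\pi}\big(f_j(\theta)+O(1/C)\big).$$

The permitted clearing error is $m^{1-c}\le\sigma m=O(M^2/C)$. By Lemma 9, the regulator sells none of $G_j$ if $\theta_j<1$, and buys none if $\theta_j>-1$. For large $C$ we conclude that

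$$\theta_j<1\implies f_j(\theta)\le\tfrac14,\qquad\qquad\theta_j>-1\implies f_j(\theta)\ge-\tfrac14 .\tag{12}$$

It follows that $-\theta_1f_1(\theta)-\theta_2f_2(\theta)\le\frac{\sqrt2}4|\theta|$. If $|\theta|\ge1/2$, the first property in Theorem 1 makes the left side at least $0.99\,|\theta|$, which is impossible. So $|\theta|<1/2$, and (12) gives $|f(\theta)|\le\sqrt2/4<1/2$. The second property yields a solution of END-OF-LINE. This proves Theorem 3. $\square$

## 4 Algorithms for Markets with Two Goods or Small Endowments

The arguments in this section are standard. They complete the proof of Theorem 2 and show that it is tight in two respects. Let $w_{\max}$ be the largest entry of any endowment.

**Theorem 4.** *For small rational $\rho$, every $\rho$-market has an exact equilibrium. Finding an $\epsilon$-approximate equilibrium*

1. *is in PPAD, even if $\epsilon$ is given in binary;*

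2. *takes time polynomial in the input length, $w_{\max}$ and $1/\epsilon$;*

3. *takes time polynomial in the input length and $\log(1/\epsilon)$ in the analogous markets with two goods.*

*Proof.* For $\mathbf q\in[-2,2]^2$, let $\mathbf p$ be the normalized price vector proportional to $(1,e^{q_1},e^{q_2})$. It lies in the interior of $K$. Define

$$\Phi_j(\mathbf q)=q_j+\frac{Z_j(\mathbf p)-Z_0(\mathbf p)}{m},\qquad j=1,2 .$$

By (4), each trader has $x_j-x_0=-q_j+O(\rho)$. Hence $|\Phi_j|\le1+O(\rho)$, and $\Phi$ maps the square to itself. It is $O(w_{\max})$-Lipschitz. It can be evaluated to any number of bits in polynomial time, by using bisection to compute $g$ and to solve (5).

Suppose that $\|\Phi(\mathbf q)-\mathbf q\|_\infty\le\epsilon/4$. Then the coordinates of $\mathbf Z$ differ by at most $\epsilon m/2$. Since $\mathbf p\cdot\mathbf Z=0$, each has absolute value at most $\epsilon m/2$. Rounding $\mathbf p$ to polynomially many bits gives a rational $\epsilon$-approximate equilibrium. Likewise, a fixed point of $\Phi$ gives an exact equilibrium, and one exists by Brouwer's theorem.

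Finding a point that is moved by at most a given amount is in PPAD for polynomial-time computable self-maps of a square whose Lipschitz constant has polynomial bit length [20, 12]. Applying this to a piecewise-linear interpolation of rounded values of $\Phi$ on a fine grid proves the first claim. The second follows by searching a grid whose mesh is a small multiple of $\epsilon/w_{\max}$. With two goods, $\Phi$ maps an interval to itself, and bisection on $\Phi(q)-q$ proves the third. $\square$

## A Existence of Equilibria in the Markets of Section 3.3

A market with an indivisible good need not have an equilibrium, so the reduction requires the following fact.

**Lemma 10.** *Every market constructed in Section 3.3.1 has an exact equilibrium with rational prices of polynomial bit length.*

*Proof.* For $\theta\in\Omega$, let $\mathcal Y_j(\theta)$ be the set of values of $Y_j$ that arise from optimal bundles of the traders of type $j$. Their vectors $\mathbf b$ sum to zero, so their numbers $t$ do too. By Lemma 9, $Y_j$ is therefore minus the sum of their integers $y_0$. Each of them has one optimal $y_0$ or two consecutive ones. Hence $\mathcal Y_j(\theta)$ is a nonempty set of consecutive integers in $[-m,m]$. Its graph is closed, since the conditions in Lemma 9 are closed.

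Map $\theta$ to the projection onto $\Omega$ of the rectangle $\theta+\operatorname{conv}\mathcal Y_1(\theta)\times\operatorname{conv}\mathcal Y_2(\theta)$. This correspondence has a closed graph and nonempty convex values, so it has a fixed point $\theta$ by Kakutani's theorem. At this point there are $Y_j\in\operatorname{conv}\mathcal Y_j(\theta)$ such that $Y_j>0$ only if $\theta_j=1$, and $Y_j<0$ only if $\theta_j=-1$. Rounding each $Y_j$ away from zero preserves its sign and puts it in $\mathcal Y_j(\theta)$.

Give the traders of each type optimal bundles that realize these values. Give the regulator $y_1=-Y_1$, $y_2=-Y_2$ and $y_0=Y_1+Y_2$. Her bundle is nonnegative because $w\ge4m$, and it is optimal by Lemma 9. All three markets clear exactly.

Finally, fix the integers $y_0$ of all traders. The remaining conditions of Lemma 9 are linear constraints on $\theta\in\Omega$ with rational coefficients of polynomial bit length. They are feasible, so they have a rational solution of polynomial bit length. Every such solution gives an exact equilibrium. $\square$
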